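\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Aa}{{\cal A}}
\newcommand{\Mm}{{\cal M}}
\newcommand{\Cc}{{\cal C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lk}{{\rm lk}}
\newcommand{\pf}{\noindent{\bf Proof:\ }}
\newcommand{\QED}{\hfill$\Box$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\title{\bf Linked plateaus and the one-sided parts of the Hofer norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We adapt the argument of Hofer and Viterbo for slow autonomous Hamiltonians to prove that the Hofer norm is not the sum of its positive and negative parts. For every $n\ge2$ there is a compactly supported Hamiltonian diffeomorphism of $\R^{2n}$ which is generated by a Hamiltonian $\ge0$, is also generated by a Hamiltonian $\le1$, and has Hofer norm greater than $1$. This answers a question of Polterovich and McDuff in dimension at least four. On tori, and more generally on closed manifolds of nonpositive curvature, the same example shows that equality fails on the universal cover of $Ham(M)$. The main step is to prove that a linking number vanishes if one path nearly minimizes both parts. The appendix contains the construction of the diffeomorphism.
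\end{abstract}

\noindent{\footnotesize{\it Mathematics Subject Classification:} 53D05, 53D35, 53D45\\
{\it Key words and phrases:} Hofer norm, one-sided seminorms, slow Hamiltonians, pseudoholomorphic curves}

\section{Background and Main Theorems}

In this paper we prove that the Hofer norm cannot be computed by optimizing the maximum and the minimum of the generating Hamiltonian separately.

Let $(M,\omega)$ be $\R^{2n}$ or a closed connected symplectic manifold. A Hamiltonian $H_t$, $0\le t\le1$, defines a vector field $X_H$ by $i(X_H)\omega=-dH$. We write $\phi^H_t$ for its flow and say that $H$ generates $\phi^H_1$. Normalize $H$ to have compact support if $M=\R^{2n}$ and zero mean if $M$ is closed, and put
$$L^+(H)=\int_0^1\max H_t\,dt,\qquad L^-(H)=-\int_0^1\min H_t\,dt.$$
The length of $H$ is $L(H)=L^+(H)+L^-(H)$. The infima of $L$, $L^+$ and $L^-$ over all Hamiltonians generating $\phi$ are the Hofer norm $\rho(\phi)$ and its {\bf one-sided parts} $\rho^+(\phi)$ and $\rho^-(\phi)$. If only the paths in one homotopy class $\tilde\phi$ are allowed, the infima are written $\tilde\rho(\tilde\phi)$ and $\tilde\rho^\pm(\tilde\phi)$. Following McDuff \cite{M}, let $\rho_f(\phi)$ be the infimum of $\tilde\rho^+(\tilde\phi)+\tilde\rho^-(\tilde\phi)$ over the lifts $\tilde\phi$ of $\phi$. Then
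$$\rho^++\rho^-\ \le\ \rho_f\ \le\ \rho .$$

Polterovich asked in \cite{P} whether $\rho=\rho^++\rho^-$. McDuff found a counterexample on a blow-up of ${\bf CP}^2$, in which the two one-sided infima are approached in different homotopy classes of paths. This left open the basic issue of whether a path with small $L^+$ and a homotopic path with small $L^-$ can be combined into one path. She records in Section 1.1 of \cite{M} that no example with $\tilde\rho\ne\tilde\rho^++\tilde\rho^-$ was known, and that the question was open on Euclidean space, even for $\R^2$ and $\R^4$.

The standard computations of the Hofer norm all give equality. It holds near the identity, by the work of Bialy--Polterovich \cite{BP}, Lalonde--McDuff \cite{LM} and McDuff \cite{M}. Call a function {\bf slow} if all its contractible closed trajectories of period at most $1$ are constant. The flow of a slow function minimizes length in its homotopy class, as was shown under various hypotheses by Hofer \cite{H}, Lalonde--McDuff \cite{LM}, Slimowitz \cite{Sl}, McDuff--Slimowitz \cite{MSl} and Entov \cite{E}. These proofs also bound the one-sided parts \cite{M}. Our main result is that equality nevertheless fails.

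\begin{theorem}\label{thm:euclid}
For every $n\ge2$ there are $\phi\in Ham^c(\R^{2n})$ and $\eps>0$ such that $\phi$ is generated by a compactly supported Hamiltonian $\ge0$, and also by one which is $\le1$, while $\rho(\phi)\ge1+\eps$. In particular,
$$\rho^+(\phi)+\rho^-(\phi)\le1<\rho(\phi).$$
\end{theorem}

\begin{theorem}\label{thm:closed}
Let $(M,\omega)$ be a closed connected symplectic manifold of dimension at least four which admits a Riemannian metric of nonpositive sectional curvature. Every Darboux ball in $M$ supports a Hamiltonian diffeomorphism $\phi$ with a lift $\tilde\phi$ such that
$$\rho_f(\phi)\ \le\ \tilde\rho^+(\tilde\phi)+\tilde\rho^-(\tilde\phi)\ <\ \rho(\phi)\ \le\ \tilde\rho(\tilde\phi).$$
\end{theorem}

Viterbo's norm \cite{V} is at most $\rho^++\rho^-$, so Theorem \ref{thm:euclid} also separates it from the Hofer norm of $\R^{2n}$, for every field of coefficients. Sorrentino and Viterbo \cite{SV} separated these two norms in a different setting, where the Hamiltonians are confined to a fixed disc cotangent bundle.

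Our diffeomorphism is the identity on two connected open sets $A$ and $B$, on which its actions differ by a number $c$. One generating path fixes $A$ and carries a sphere in $B$ once around a sphere in $A$. The other fixes $B$ and moves $A$ instead. We show that this linking is impossible for a path of length close to $c$.

The tool is the one on which \cite{Sl} rests. Hofer and Viterbo \cite{HV} perturb the Cauchy--Riemann equation by a multiple of an autonomous Hamiltonian, pin the solutions to a region where the Hamiltonian is extremal, and observe that the moduli space stays compact if the Hamiltonian is slow. We apply this twice on $M\times M$, to the function $H_t(y)-H_t(x)$. The first application produces planes of small energy asymptotic to the trajectories of points of $B\times A$. The second shows that these planes have zero intersection number with the diagonal. It depends on the fact that $H_t(y)-H_t(x)$ vanishes on the diagonal, and this is where one path differs from two.

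\medskip
\noindent{\bf Remark} The case of $\R^2$ remains open: our construction needs the sphere $S^{n-1}$ to be connected. The number $\eps$ that we obtain is small, and we do not know whether $\rho$ and $\rho^++\rho^-$ are equivalent norms on $\R^{2n}$.
\medskip

In related work, Alves and Meiwes \cite{AM} prove that braids of periodic orbits on surfaces persist under Hofer-small perturbations. They use positivity of intersections, which is not available in our dimensions. Slow functions supported near a Lagrangian of nonpositive curvature were used in Hofer geometry by Py \cite{Py}. The commutator in the appendix is similar in spirit to the barbell diffeomorphisms of Budney and Gabai \cite{BG}.

Section 2 defines the linking number and states a criterion which bounds the Hofer norm from below. Section 3 proves the criterion, and Section 4 deduces the main theorems. The appendix constructs the example.

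\section{A criterion for bounding the Hofer norm}

Throughout Sections 2 and 3, $M$ is as in Theorem \ref{thm:closed} and has dimension $2n$. By the Cartan--Hadamard theorem, $\pi_2(M)=0$, no closed geodesic is contractible, and we may fix a diffeomorphism of the universal cover $\tilde M$ with $\R^{2n}$. We also fix a Darboux ball $W\subset M$ and identify it with one of its lifts. Distances in $W$ and $W\times W$ are Euclidean.

\subsection{Results of Seidel}

We compare all paths with given endpoints, so we need the following facts about loops.

\begin{theorem}\label{thm:seidel}
{\rm (Seidel \cite{Se}; see also \cite{LMP})} Let $X$ be a closed connected symplectic manifold with $\pi_2(X)=0$. Let $\ell_t$ be a loop in $Ham(X)$ based at the identity, and let $Y_\ell\to S^2$ be the fibration with clutching function $\ell$. Then the orbits of $\ell$ are contractible, the vertical tangent bundle has degree zero on every section of $Y_\ell$, and for regular data the number of pseudoholomorphic sections through a given point is odd.
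\end{theorem}

The last two assertions express the invertibility of Seidel's element. Here quantum homology is $H_*(X;\Z_2)$ with the intersection product, and its only homogeneous unit is $[X]$.

If $x$ is a fixed point of $\phi^H_1$ whose trajectory bounds a disc $D$, its action is
$$\Aa_H(x)=\int_0^1H_t(\phi^H_t(x))\,dt-\int_D\omega .$$
The action is locally constant on any open set of such fixed points.

\subsection{Plateaus and their linking number}

From now on Hamiltonians on closed manifolds are not normalized. This does not affect their length.

\begin{definition}\label{def:plateau}
Two disjoint connected open sets $A,B\subset W$ are {\bf plateaus of height} $c>0$ for $\phi\in Ham(M)$ if $\phi$ is the identity on $A\cup B$ and there are points $a\in A$ and $b\in B$, one-periodic Hamiltonians $H^A$ and $H^B$ which both generate $\phi$, and slow functions $F_A,F_B:M\to[0,c]$, such that
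\begin{description}
\item[(i)] $F_A=c$ and $H^A_t=H^B_t=0$ on a neighborhood of $a$;
\item[(ii)] $F_B=c$ and $H^A_t=H^B_t=c$ on a neighborhood of $b$;
\item[(iii)] $H^A_t\ge F_B$ and $H^B_t\le c-F_A$ everywhere.
\end{description}
\end{definition}

Suppose that we are also given closed connected submanifolds $N_A\subset A$ and $N_B\subset B$ of dimension $n-1$, and put $N=N_B\times N_A$.

\begin{lemma}\label{lem:invariance}
Let $H$ be any Hamiltonian generating $\phi$, and let $\tilde\psi_t$ be the lift of its flow to $\tilde M=\R^{2n}$. Then $\tilde\psi_1$ is the identity on $A\cup B$, and $\Aa_H(y)-\Aa_H(x)=c$ for $(y,x)\in B\times A$. The mod $2$ degree of
$$N\times S^1\to S^{2n-1},\qquad (y,x,t)\mapsto\frac{\tilde\psi_t(y)-\tilde\psi_t(x)}{|\tilde\psi_t(y)-\tilde\psi_t(x)|}$$
does not depend on $H$.
\end{lemma}

\pf Write $\phi^H_t=\ell_t\circ\phi^{H^A}_t$. The loop $\ell$ has contractible orbits, so it lifts to a loop of diffeomorphisms of $\tilde M$. The flow of $H^A$ fixes $a$ and $b$. Hence $\tilde\psi_1$ fixes $a$ and $b$, and by connectedness it fixes $A$ and $B$ pointwise.

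The loop $\ell$ is generated by $H_t-H^A_t\circ\ell_t^{-1}$, and all its orbits have the same action $k$. By (i) and (ii), $\Aa_H(a)=k$ and $\Aa_H(b)=k+c$. The action is constant on $A$ and on $B$, which proves the second assertion.

The flow of $H$ is homotopic with fixed endpoints to the concatenation of $\ell$ with the flow of $H^A$, and degrees add under concatenation. The space $Z$ of pairs of distinct points of $\R^{2n}$ is homotopy equivalent to $S^{2n-1}$. Since $\dim N=2n-2$, the inclusion $N\subset Z$ is null-homotopic. The map defined by $\ell$ extends to $Z\times S^1$. Its restriction to $N\times S^1$ therefore factors through $S^1$ up to homotopy, and has degree zero. \QED

We call this degree the {\bf linking number} $\lk(\phi)\in\Z_2$.

Put $p_0=(b,a)$, and choose a connected open set $U\supset N\cup\{p_0\}$ with compact closure in $B\times A$. Call $r>0$ {\bf admissible} if $r^2\le c$, the closed $r$-neighborhood $U_r$ of $U$ is a compact subset of $B\times A$, and the neighborhoods in (i) and (ii) contain the closed $r$-balls about $a$ and $b$. Every small $r$ is admissible, and admissibility depends only on the data inside $W$.

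\begin{theorem}\label{thm:criterion}
Suppose that $\phi$ has plateaus of height $c$ with $\lk(\phi)=1$, and let $r$ be admissible. Then $\rho(\phi)\ge c+r^2/50$.
\end{theorem}

The hypotheses are met by the following example, which is constructed in the appendix.

\begin{prop}\label{prop:example}
Let $n\ge2$. On $\R^{2n}$ there are a number $c>0$, bounded sets $A,B,N_A,N_B$, and compactly supported functions $H^A,H^B,F_A,F_B$ with the following properties.
\begin{description}
\item[(a)] $H^A\ge0$ and $H^B\le c$. Their flows have the same time-one map $\phi$, and are homotopic with fixed endpoints in $Ham^c(\R^{2n})$.
\item[(b)] Let $W$ be a ball containing these sets and all supports. Embed it symplectically in $M$ and extend the functions by zero. Then Definition \ref{def:plateau} holds, and $\lk(\phi)=1$.
\end{description}
\end{prop}

\section{The vanishing of the linking number}

We now prove Theorem \ref{thm:criterion}. We first isolate the compactness statement of Hofer and Viterbo. We then introduce a moduli space of planes and apply that statement to it twice. All curves lie in
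$$(X,\Omega)=(M\times M,\ \omega\oplus-\omega),$$
which contains no non-constant holomorphic spheres. The diagonal is denoted by $\Delta$.

\subsection{Hofer and Viterbo's compactness argument}

Our equations have the form
\begin{equation}\label{eq:CR}
\big(du-X_K(u)\big)^{0,1}=\nu(w,u).
\end{equation}
Here $K$ is a one-form on a domain in $\C$ with values in $C^\infty(X)$, the $(0,1)$-part is taken with respect to a family $J_w$ of compatible almost complex structures, and $\nu$ is an inhomogeneous term used for transversality. The two components of $K$ will always Poisson commute. The energy $E(u)=\frac12\int|du-X_K|^2$ over a compact region $\Sigma$ is then
\begin{equation}\label{eq:energy}
\int_\Sigma u^*\Omega-\int_{\partial\Sigma}K(u)+\int_\Sigma(dK)(u)+\int_\Sigma|\nu|^2 ,
\end{equation}
where $dK$ is the exterior derivative in the domain variables; compare Chapter 8 of \cite{MS}. For $z\in\C$ put $\theta_z=\frac1{2\pi}\arg(w-z)$.

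\begin{lemma}\label{lem:HV}
Let $G:X\to\R$ be slow, and let $O$ be an open set on which $G=\max G$. Let $u_i$ be smooth maps of the open unit disc, of bounded energy, which solve (\ref{eq:CR}) away from $0$ for the data
$$K_i-\lambda_iG\,d\theta_0,\qquad J_i,\qquad\nu_i .$$
Assume that $\lambda_i\in[0,1]$, that $K_i,J_i,\nu_i$ are smooth on the closed disc and converge in $C^\infty$, and that $u_i(0)\to p\in O$. Then a subsequence of $u_i$ converges in $C^\infty_{loc}$ on the whole open disc.
\end{lemma}

\pf We may assume that $\lambda_i\to\lambda$. In cylindrical coordinates on the punctured disc the coefficients of the equation are bounded in $C^\infty$. No sphere can bubble off, so in these coordinates the derivatives of $u_i$ are uniformly bounded on $\{0<|w|\le\frac12\}$. For the same reason they are bounded on compact subsets of the punctured disc.

Choose a closed ball $Z\subset O$ centered at $p$, and let $r_i\le\frac12$ be the largest radius such that $u_i(\{|w|\le r_i\})\subset Z$. The singular term vanishes along $u_i$ on this disc, because $X_G=0$ on $O$. If a subsequence of $r_i$ is bounded away from zero, the usual compactness theorem finishes the proof.

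Suppose that $r_i\to0$. A subsequence of the maps $w\mapsto u_i(r_iw)$ converges on $\C\setminus\{0\}$ by the derivative bounds. It may be taken to converge on the open unit disc too, since the equation is nonsingular there. The limit $u:\C\to X$ has finite energy and solves (\ref{eq:CR}) with $K=-\lambda G\,d\theta_0$, $\nu=0$ and constant $J$. It is not constant, since $u(0)=p$ and its image meets $\partial Z$. By (\ref{eq:energy}), its energy on $\{|w|\le R\}$ is
$$\int_{|w|\le R}u^*\Omega+\lambda\int_{|w|=R}\big(G(u)-\max G\big)\,d\theta_0\ \le\ \int_{|w|\le R}u^*\Omega .$$
Along some sequence $R\to\infty$, the loops $u|_{|w|=R}$ converge smoothly to a contractible one-periodic trajectory of $-\lambda G$. This trajectory is constant because $G$ is slow. As $\pi_2(X)=0$, the right hand side tends to zero. Thus $E(u)=0$, so $u$ is constant along rays and hence constant. This is a contradiction. \QED

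\subsection{Planes of small energy}

Let $\phi$ have plateaus of height $c$, put $\eps=r^2/50$, and assume that
$$\rho(\phi)<c+\eps .$$
We must show that $\lk(\phi)=0$. After reparametrizing time, we may choose a Hamiltonian $H$ generating $\phi$ which vanishes for $t$ near $0$ and $1$ and satisfies $\max H_t-\min H_t\le c+\eps$ for all $t$. The function
$$P_t(y,x)=H_t(y)-H_t(x)$$
generates $\Psi_t=\phi^H_t\times\phi^H_t$ on $X$. It is at most $c+\eps$, it vanishes on $\Delta$, and by Lemma \ref{lem:invariance} its action on $B\times A$ equals $c$.

The compact set $\bigcup_t\Psi_t(U_r)$ is disjoint from $\Delta$. Choose a neighborhood $V$ of $\Delta$ whose closure misses this set and on which $|P_t|\le\eps$. Let $\chi:X\to[0,1]$ vanish near $\Delta$ and equal $1$ outside $V$, and put $\hat P_t=\chi P_t$. Then
$$\hat P_t\le c+\eps,\qquad|P_t-\hat P_t|\le\eps .$$

Write $w=e^{2\pi(s+it)}$, and fix a nondecreasing function $\beta$ with $\beta(s)=0$ for $s\le0$ and $\beta(s)=1$ for $s\ge1$. Let $J_0$ be a compatible almost complex structure on $X$ which is the standard flat one near $U_r$. Choose $J_w$, $w\in\C$, so that for $s\ge1$ it is independent of $s$ and equals $(\Psi_t)_*J_0$ on $\Psi_t(U_r)$. This condition is periodic in $t$ because $\Psi_1$ is the identity near $U_r$. The term $\nu$ will be supported over $\{|w|<1\}$ and satisfy $\int\sup_X|\nu|^2\le\eps$.

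A map $u:\C\to X$ {\bf ends at} $p\in U$ if $v(s,t)=\Psi_t^{-1}(u(s,t))$ converges to $p$ as $s\to\infty$, uniformly in $t\in[0,1]$. Let $\Mm$ be the space of solutions of (\ref{eq:CR}) with
\begin{equation}\label{eq:main}
K=\beta(s)\hat P_t\,dt
\end{equation}
which end at some point of $U$, and let $ev:\Mm\to U$ record that point. Wherever $s\ge1$ and $v$ lies in the interior of $U_r$, the equation says that $v$ is $J_0$-holomorphic. In particular $v$ extends holomorphically over $\infty$. Formula (\ref{eq:energy}) gives
\begin{equation}\label{eq:small}
E(u)=-\Aa_P(ev(u))+\iint\beta'(s)\hat P_t(u)\,ds\,dt+\int|\nu|^2\ \le\ 2\eps .
\end{equation}

We have no control over $\Psi_t$ at intermediate times. The next lemma uses only the flat geometry of the ball $B_r(p)$.

\begin{lemma}\label{lem:confine}
Let $u:\C\to X$ end at $p\in U$ and solve an equation (\ref{eq:CR}) whose data agree with those above at all points with $s\ge1$ and $u(s,t)\in\Psi_t(B_r(p))$. If $E(u)\le3\eps$, then $v(s,t)\in B_{3r/4}(p)$ for all $s\ge2$.
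\end{lemma}

\pf On the disc $\{s>1\}\cup\{\infty\}$, define $d=|v-p|$ where $v\in B_r(p)$ and $d=r$ elsewhere. This function is well defined and locally Lipschitz. On $\{d<r\}$ the map $v$ is holomorphic, with area $\iint|\partial_tv|^2\le3\eps<r^2/16$. By the Cauchy--Schwarz inequality there is $s_*\in(1,2)$ such that $d$ oscillates by less than $r/4$ on the circle $\{s=s_*\}$.

Recall that a non-constant holomorphic curve which is proper in a Euclidean ball of radius $r/4$ and passes through its center has area at least $\pi r^2/16$. If $d\ge r/4$ on the whole circle, this applies to the part of $v|_{s>s_*}$ in $B_{r/4}(p)$ and gives a contradiction. Hence $d<r/2$ on the circle. If $d(w)=3r/4$ at a point $w$ with $s>s_*$, the same estimate applies in $B_{r/4}(v(w))$, a ball which lies in $B_r(p)$ and misses the image of the circle. This is again a contradiction. Since $d(\infty)=0$, we have $d<3r/4$ on $\{s\ge s_*\}$. \QED

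Using $v$ as coordinate near $\infty$, we regard solutions as sections of a bundle over $S^2$. Near each solution, every problem below is then a standard Fredholm problem on a closed curve. The term $\nu$ can be varied freely along the graph of $u$ over the unit disc. So the universal moduli spaces are manifolds, and evaluation at distinct points of $S^2$ is a submersion; see \cite{MS}. By the Sard--Smale theorem, we may choose one small $\nu$ for which the finitely many moduli spaces below are all regular, including their point constraints and the end values of their parameters.

\subsection{The evaluation map has odd degree}

\begin{prop}\label{prop:degree}
The space $\Mm$ is a manifold of dimension $4n$, and $ev:\Mm\to U$ is proper and has mod $2$ degree $1$.
\end{prop}

\pf Suppose that $ev(u_i)$ converges in $U$. By (\ref{eq:small}) and the absence of spheres, a subsequence converges on compact subsets of $\C$. By Lemma \ref{lem:confine} and Montel's theorem, a subsequence of the $v_i$ converges near $\infty$. So $ev$ is proper. The Fredholm index at $u$ depends only on $ev(u)$, since $\pi_2(X)=0$, and it is constant on the connected set $U$. It therefore suffices to compute the index and the number of solutions over $p_0$.

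Put
$$P^0_t(y,x)=H^A_t(y)-H^B_t(x),\qquad F(y,x)=F_B(y)+F_A(x)-c .$$
By Definition \ref{def:plateau}, the function $F$ is slow, $F\le P^0_t$, and $F=P^0_t=c=\max F$ on $B_r(p_0)$. Both $P$ and $P^0$ generate $\phi\times\phi$. Hence $\ell_t=\Psi_t\circ(\phi^{P^0}_t)^{-1}$ is a loop. It is generated by $\Lambda_t=P_t-P^0_t\circ\ell_t^{-1}$, and it agrees with $\Psi_t$ on $B_r(p_0)$. Consider the form
$$K'=\Big(\beta(s)\hat P_t+\beta(s-2)(P_t-\hat P_t)+\beta(s-3)(F-P^0_t)\circ\ell_t^{-1}\Big)dt .$$
Choose $J'$ equal to $J$ for $s\le2$, equal to $(\ell_t)_*J_0$ for $s\ge4$, and equal to $J$ on $\Psi_t(B_r(p_0))$ for all $s\ge1$.

The third term of $K'$ is nonincreasing in $s$. So (\ref{eq:energy}) shows that a solution for $(K',J')$ ending at $p_0$ has energy at most $3\eps$. The data $(K',J')$ and $(K,J)$ agree for $s\le2$, and they agree on $\Psi_t(B_r(p_0))$ for $s\ge1$. Lemma \ref{lem:confine} applies to both equations and shows that they have the same solutions ending at $p_0$.

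Now consider the solutions ending at $p_0$ for the structure $J'$ and the forms
$$K^\mu=\mu K'+(1-\mu)\beta(s)\Lambda_t\,dt,\qquad0\le\mu\le1 .$$
Their energies are uniformly bounded by (\ref{eq:energy}). For $s\ge4$ we have $K^\mu=(\Lambda_t+\mu F\circ\ell_t^{-1})dt$, so $\ell_t^{-1}u$ solves the equation with data $(\mu F\,dt,J_0)$. In the coordinate $1/w$ this form is $-\mu F\,d\theta_0$. Lemma \ref{lem:HV} therefore shows that the space of all pairs $(\mu,u)$ is compact.

At $\mu=0$ the solutions are the pseudoholomorphic sections of $Y_\ell$ through a point. By Theorem \ref{thm:seidel}, the index without the point constraint is $\dim X=4n$, and the number of solutions is odd. The pairs $(\mu,u)$ form a compact one-dimensional cobordism, so the number of solutions is also odd at $\mu=1$. \QED

\subsection{Intersections with the diagonal}

If $u$ ends at $p\in U$, lift it to the map $(u',u''):\C\to\R^{2n}\times\R^{2n}$ which is asymptotic to the lifted trajectory of $p$, and put
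$$D(u,w)=u'(w)-u''(w).$$
If $D(u,w)=0$, then $u(w)\in\Delta$. By Proposition \ref{prop:degree}, $\Mm_N=ev^{-1}(N)$ is a closed manifold of dimension $2n-2$ which maps to $N$ with mod $2$ degree $1$.

\begin{lemma}\label{lem:count}
The number of zeros of $D:\Mm_N\times\C\to\R^{2n}$ is congruent to $\lk(\phi)$ modulo $2$.
\end{lemma}

\pf By Lemma \ref{lem:confine} there are no zeros with $s\ge2$. So the parity of the number of zeros is the mod $2$ degree of $D/|D|$ on $\Mm_N\times\{s=2\}$. There $u=\Psi_t(v)$, with $v$ in the convex set $B_r(ev(u))\subset B\times A$. Move $v$ linearly to $ev(u)$. During this homotopy $\Psi_t(v)$ stays off $\Delta$. At its end we have the composition of $\Mm_N\times S^1\to N\times S^1$ with the map of Lemma \ref{lem:invariance}. \QED

\begin{prop}\label{prop:even}
The number of zeros of $D:\Mm_N\times\C\to\R^{2n}$ is even.
\end{prop}

\pf Identify a neighborhood of the Lagrangian $\Delta$ with a neighborhood of the zero section in $T^*M$. Let $G:X\to[0,c]$ be a function of the length of the covector, taken in the metric of nonpositive curvature, such that $G=c$ near $\Delta$ and $\chi=0$ near the support of $G$. A non-constant closed trajectory of $G$ projects to a closed geodesic. Since $\pi_1(\Delta)$ injects into $\pi_1(X)$, it is not contractible. Thus $G$ is slow, however thin its support may be.

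Let $\Cc$ be the space of triples $(\lambda,z,u)$, where $\lambda\in[0,1]$, $z\in\C$, and $u:\C\to X$ is a smooth map which ends at a point of $N$, satisfies $D(u,z)=0$, and solves (\ref{eq:CR}) away from $z$ with
$$K=\beta(s)\big(\hat P_t+\lambda G\big)dt-\lambda G\,d\theta_z .$$
The components of $K$ commute because $\hat P_t$ and $G$ have disjoint supports. Since $X_G$ vanishes near $u(z)$, the equation is nonsingular in a neighborhood of each solution. So $\Cc$ is a one-dimensional manifold, and its part over $\lambda=0$ is the set of zeros that we wish to count.

The disjointness of the supports also gives $\hat P_t+\lambda G\le c+\eps$. Apply (\ref{eq:energy}) to a large disc with a small disc about $z$ removed. As $G(u(z))=c$, the inner boundary contributes $-\lambda c$ in the limit. Therefore
$$E(u)\ \le\ -c-\lambda c+(c+\eps)+\eps\ =\ 2\eps-\lambda c .$$
Since $c\ge r^2>2\eps$, there are no solutions with $\lambda=1$.

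The support of $G$ misses $\Psi_t(U_r)$, so Lemma \ref{lem:confine} applies to all elements of $\Cc$. It confines $z$ to the disc $\{s<2\}$, and it gives compactness near $\infty$ as before. Lemma \ref{lem:HV}, in the coordinate $w-z$, gives compactness near $z$. Elsewhere compactness follows from the absence of spheres. Hence $\Cc$ is a compact one-manifold whose boundary is its part over $\lambda=0$, and this boundary has an even number of points. \QED

Lemma \ref{lem:count} and Proposition \ref{prop:even} give $\lk(\phi)=0$ whenever $\rho(\phi)<c+r^2/50$. This proves Theorem \ref{thm:criterion}.

\section{Proofs of main theorems}

The properties in Proposition \ref{prop:example} are preserved if we dilate $\R^{2n}$ by a factor $\tau$ and multiply $c$ and all the functions by $\tau^2$. We use this in both proofs.

\medskip
\noindent{\bf Theorem \ref{thm:euclid}} {\it For every $n\ge2$ there are $\phi\in Ham^c(\R^{2n})$ and $\eps>0$ such that $\phi$ is generated by a compactly supported Hamiltonian $\ge0$, and also by one which is $\le1$, while $\rho(\phi)\ge1+\eps$.}
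\medskip

\pf Take the example of Proposition \ref{prop:example}, scaled so that $c=1$. The Hamiltonians $H^A$ and $H^B$ show that $\rho^-(\phi)=0$ and $\rho^+(\phi)\le1$. Fix $U$ and an admissible $r$.

Let $H$ be any compactly supported Hamiltonian generating $\phi$. Choose a ball $W$ containing its support and the example, and embed $W$ in a large flat torus. Extension by zero does not change $L(H)$, so Theorem \ref{thm:criterion} gives $L(H)\ge1+r^2/50$. The torus depends on $H$, but $r$ does not. \QED

\noindent{\bf Theorem \ref{thm:closed}} {\it Let $M$ be closed and connected, of dimension at least four, with a metric of nonpositive curvature. Every Darboux ball supports a Hamiltonian diffeomorphism $\phi$ with a lift $\tilde\phi$ such that $\tilde\rho^+(\tilde\phi)+\tilde\rho^-(\tilde\phi)<\rho(\phi)$.}
\medskip

\pf Scale the example, together with the homotopy in (a), to fit in the ball. The flows of $H^A$ and $H^B$ define the same lift $\tilde\phi$. They have the same Calabi invariant, so $H^A$ and $H^B$ have the same mean value $m$ over $[0,1]\times M$. After normalization, $H^B\le c$ gives $\tilde\rho^+(\tilde\phi)\le c-m$, and $H^A\ge0$ gives $\tilde\rho^-(\tilde\phi)\le m$. The sum is at most $c$, whereas $\rho(\phi)>c$ by Theorem \ref{thm:criterion}. The other two inequalities of the theorem hold by definition. \QED

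\appendix
\section{Appendix}

Here we prove Proposition \ref{prop:example}. We first construct a diffeomorphism which can be reached by fixing either of two sets, and then compose it with an autonomous flow which puts these sets at different heights.

\subsection{A commutator with linking number one}

Write $\R^{2n}=\R^n\times\R^n$ as a product of Lagrangian subspaces. Let $e\in\R^n$ be a unit vector, let $S\subset\R^n$ be the unit sphere, and put
$$\Gamma=S\cup\{-\tau e\mid\tau\ge1\}.$$
This closed set is connected because $n\ge2$. Define
$$\Gamma_A=\Gamma\times0,\qquad\Gamma_B=0\times\Gamma,\qquad N_A=S\times0,\qquad N_B=0\times S .$$

Let $h_t$ be the flow of a vector field which is compactly supported in $\{|q|<3\}$ and equals $2e$ near the segment from $0$ to $2e$. Then $h_t(0)=2te$ for $0\le t\le1$. Neither $\Gamma$ nor $h_1^{-1}(\Gamma)$ contains $0$, so both miss $\{|q|\le\eta\}$ for some $\eta\in(0,1)$. By cutting off the Hamiltonians of the cotangent lifts of $h_t$, we obtain Hamiltonian flows $g_t$ and $f_t$ such that
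$$g_t(q,0)=(h_t(q),0),\qquad f_t(0,q')=(0,h_t(q')),$$
with Hamiltonians supported in $\{|q|<3,\ |q'|<\eta\}$ and $\{|q|<\eta,\ |q'|<3\}$ respectively. The support of $f_t$ misses $\Gamma_A$ and $g_1^{-1}(\Gamma_A)$. The support of $g_t$ misses $\Gamma_B$ and $f_1^{-1}(\Gamma_B)$. Put
$$\sigma_{s,t}=f_s\,g_t\,f_s^{-1}g_t^{-1},\qquad\sigma=\sigma_{1,1}.$$

\begin{lemma}\label{lem:twopaths}
The paths $\sigma_{t,1}$ and $\sigma_{1,t}$ from the identity to $\sigma$ are homotopic with fixed endpoints. They are generated by Hamiltonians $R^A$ and $R^B$ supported in compact subsets $Z_A$ and $Z_B$ of the ball of radius $4$, with $Z_A\cap\Gamma_A=Z_B\cap\Gamma_B=\emptyset$.
\end{lemma}

\pf The first assertion holds because $\sigma_{s,t}$ is the identity when $s=0$ or $t=0$. If $x$ is near $\Gamma_A$, then $f_t$ fixes both $x$ and $g_1^{-1}(x)$, so $\sigma_{t,1}(x)=x$ for all $t$. The compactly supported Hamiltonian of this path is therefore locally constant on a fixed neighborhood of $\Gamma_A$. Since $\Gamma_A$ is connected and unbounded, it vanishes near $\Gamma_A$. If $y$ is near $\Gamma_B$, then $g_t$ fixes both $y$ and $f_1^{-1}(y)$, and the same argument applies to $\sigma_{1,t}$. \QED

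\begin{lemma}\label{lem:one}
For the path $\sigma_{t,1}$, the degree in Lemma \ref{lem:invariance} is $1$.
\end{lemma}

\pf Consider the map
$$N_B\times N_A\times[0,1]^2\to\R^{2n}\times\R^{2n},\qquad(y,x,s,t)\mapsto\big(f_sg_tf_s^{-1}(y),\ x\big).$$
It equals $(y,x)$ when $s=0$, $s=1$ or $t=0$, and it equals $(\sigma_{s,1}(y),\sigma_{s,1}(x))$ when $t=1$. It is thus a homotopy from constant loops to the loops that define the degree. That degree is the mod $2$ intersection number of the homotopy with the diagonal.

Since $f_s(x)=x$, applying $(f_sg_t)^{-1}$ to both entries turns the pair into
$$\big(f_s^{-1}(y),\ g_t^{-1}(x)\big)\in(0\times\R^n)\times(\R^n\times0).$$
The entries agree only if both are zero, that is, if $y=(0,2se)$ and $x=(2te,0)$. This happens exactly once, at $s=t=\frac12$. The intersection is transverse, because $(q,t)\mapsto h_t^{-1}(q)$ is a local diffeomorphism from $S\times[0,1]$ to $\R^n$ at $(e,\frac12)$. \QED

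\subsection{The plateaus}

Reparametrize the two paths so that $R^A_t$ and $R^B_t$ vanish for $t$ near $0$ and $1$. Choose $c>0$ with $|R^A|,|R^B|\le c/2$.

Let $F_0:\R^{2n}\to[0,c]$ be a compactly supported slow function which equals $c$ near the origin. A function of $\pi|x|^2$ whose slope is everywhere less than $1$ in absolute value will do. Let $D_0$ be a closed ball about the origin containing its support. Put $a=(-ke,0)$ and $b=(0,-ke)$, and let $F_A,D_A$ and $F_B,D_B$ be the translates of $F_0,D_0$ centered at $a$ and $b$. For large $k$, the balls $D_A$ and $D_B$ miss the ball of radius $4$, and
$$C_A=D_A\cup(\Gamma_A\cap\{|x|\le k\}),\qquad C_B=D_B\cup(\Gamma_B\cap\{|x|\le k\})$$
are disjoint compact connected sets. They satisfy $C_A\cap Z_A=C_B\cap Z_B=\emptyset$.

Choose $\chi_A,\chi_B:\R^{2n}\to[0,1]$ with disjoint compact supports, such that $\chi_A$ vanishes on $Z_A$ and equals $1$ on a connected open set $A\supset C_A$, while $\chi_B$ vanishes on $Z_B$ and equals $1$ on a connected open set $B\supset C_B$. Let $\kappa:\R^{2n}\to[0,1]$ have compact support and equal $1$ on these two supports and on $Z_A\cup Z_B$. The function
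$$T=\frac c2\,\kappa\,(1-\chi_A+\chi_B)$$
takes values in $[0,c]$ and satisfies
$$T|_A=0,\qquad T|_B=c,\qquad T|_{Z_A}\ge c/2,\qquad T|_{Z_B}\le c/2 .$$
Define
$$\phi=\phi^T_1\circ\sigma,\qquad H^A_t=(T+R^A_t)\circ\phi^T_{-t},\qquad H^B_t=(T+R^B_t)\circ\phi^T_{-t}.$$
These Hamiltonians are one-periodic. Their flows are $\phi^T_t\circ\phi^{R^A}_t$ and $\phi^T_t\circ\phi^{R^B}_t$, which end at $\phi$ and are homotopic by Lemma \ref{lem:twopaths}. The inequalities for $T$ give $H^A\ge0$ and $H^B\le c$. This proves (a).

The flow $\phi^T_t$ fixes $A\cup B$ pointwise. So does $\sigma$, since its support lies in $Z_A\cap Z_B$. Hence $\phi$ is the identity on $A\cup B$. Both $H^A$ and $H^B$ equal $0$ on $D_A$ and $c$ on $D_B$. This gives (i) and (ii) of Definition \ref{def:plateau}, and together with (a) it gives (iii).

Finally, the flow of $H^A$ is homotopic with fixed endpoints to the path $\sigma_{t,1}$ followed by the path $\phi^T_t\circ\sigma$. The second of these fixes $N_A$ and $N_B$ pointwise. Lemma \ref{lem:one} therefore gives $\lk(\phi)=1$, which proves (b). \QED

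\end{document}
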